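\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setenumerate[1]{label=(\alph*)}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Qcoh}{\operatorname{Qcoh}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\thick}{\operatorname{thick}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\id}{\operatorname{id}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
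\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\PP}{\mathbb{P}}

\title[The telescope conjecture fails for surfaces]{The telescope conjecture fails for smooth projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth projective surfaces, among them rational surfaces and products of curves, whose derived category of quasi-coherent sheaves has a nonzero smashing subcategory without nonzero compact objects. Varieties with this property exist in the birational class of every smooth projective variety of dimension at least two, in any characteristic. The bound on the dimension is sharp.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $k$, and let $D(X)=D(\Qcoh(X))$ be its unbounded derived category. A localizing subcategory of $D(X)$ is \emph{smashing} if its inclusion has a right adjoint that preserves coproducts. Any set of perfect complexes generates a smashing subcategory. The \emph{telescope conjecture} for $X$ asserts that there are no others. No compatibility with the tensor product is assumed.

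We say that the conjecture \emph{fails strongly} for $X$ if $D(X)$ has a nonzero smashing subcategory that contains no nonzero perfect complex.

\begin{theorem}[{Failure in every birational class, see Corollary~\ref{c:birational}}]
\label{t:intro-birational}
Let $X$ be a smooth projective variety of dimension at least two. Then the telescope conjecture fails strongly for the blow-up of $X$ in a suitable finite set of points.
\end{theorem}

There are also counterexamples among very familiar varieties.

\begin{theorem}[{see Corollaries~\ref{c:surfaces}, \ref{c:fano} and Theorem~\ref{t:products}}]
\label{t:intro-examples}
The telescope conjecture fails strongly for each of the following varieties:
\begin{enumerate}
\item a smooth projective surface containing a smooth curve of genus at least two whose normal bundle is nontrivial of degree zero, for example a suitable blow-up of $\PP^1\times\PP^1$ in twelve points;
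\item a product of two smooth projective curves of genus at least two;
\item the blow-up of $\PP^3$ along a line, which is a toric Fano threefold.
\end{enumerate}
\end{theorem}

The conjecture is true for smooth projective curves (Proposition~\ref{p:curves}). Hence it holds for all smooth projective varieties of dimension $n$ if and only if $n\leq 1$. We do not attempt to decide it for every individual variety.

The conjecture comes from stable homotopy theory, where it is due to Bousfield and Ravenel. Neeman proved it for affine Noetherian schemes \cite{Ne92}. Keller showed that it fails for a non-Noetherian commutative ring \cite{Ke}; see also \cite{BS}. Its variant for tensor ideals holds for all Noetherian schemes and for many stacks, see \cite{HR} and the references there.

On a projective variety there are many localizing subcategories that are not tensor ideals, and much less is known about them. Krause and \v{S}\v{t}ov\'{\i}\v{c}ek proved the conjecture for hereditary rings \cite{KS}, and this covers $\PP^1$. Antieau pointed out in \cite[Section~1]{An} that $\PP^1$ was the only non-affine variety for which it was known to hold. Frolov has recently announced a counterexample among abstract smooth and proper categories \cite[Theorem~1.3]{Fr}; the announcement does not specify the category. We know of no counterexample in the literature that is the derived category of a smooth projective variety.

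Our main tool is a criterion which is verified entirely with coherent sheaves (Theorem~\ref{t:criterion}). It asks for simple sheaves arranged along a binary tree and joined by extension classes, subject to two vanishing conditions. The first condition says that certain Yoneda products are zero. It allows us to factor a nonzero morphism of perfect complexes again and again, and this produces a smashing subcategory. The second condition says that certain natural operations on multiplicity spaces compose to zero. It provides test objects which exclude all nonzero perfect complexes from this subcategory. In our main application the second condition follows from the naturality of multiplication by the equation of a divisor.

The passage from idempotent ideals of morphisms to smashing subcategories is due to Krause \cite{Kr00,Kr05}. Our factorizations resemble those of morphisms between string modules in \cite{Sc}. Their bookkeeping follows the description of objects as arcs between marked points, as in \cite{HKK}. We use no results from the last two papers.

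\subsection*{Conventions}
The field $k$ is algebraically closed of arbitrary characteristic. Varieties, in particular curves and surfaces, are integral. Categories and functors are $k$-linear. We write $\Hom^*(P,Z)=\bigoplus_n\Hom(P,Z[n])$, and orthogonals are taken with respect to $\Hom^*$. The thick and the localizing subcategory generated by a set $U$ of objects are denoted by $\thick(U)$ and $\Loc(U)$. A sheaf on a closed subscheme is identified with its direct image.

\section{Smashing subcategories}

\subsection{Compactly generated categories}
\label{ss:facts}

We use the following standard results from \cite{BN,Ne96}. In a triangulated category with coproducts, idempotents split. If $U$ is a set of compact objects in such a category, then $\Loc(U)$ is compactly generated, it equals ${}^\perp(U^\perp)$, and the compact objects lying in it are those of $\thick(U)$. On a compactly generated triangulated category, any cohomological functor that turns coproducts into products is representable (Brown representability). If $X$ is a smooth projective variety, then $D(X)$ is compactly generated. Its compact objects are the perfect complexes, that is, the complexes with bounded coherent cohomology.

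Let $\cT$ be compactly generated, with subcategory $\cT^c$ of compact objects. By \cite[Proposition~2.3]{Kr00}, a homological functor $H$ from $\cT^c$ to vector spaces extends to a coproduct preserving homological functor on $\cT$, uniquely up to isomorphism. The extension is given by
\begin{equation}
\label{eq:extension}
H(T)=\colim_{Q\to T,\ Q\in\cT^c}H(Q).
\end{equation}

\begin{lemma}
\label{l:represent}
Let $\cT$ be compactly generated. There is an additive functor $h\mapsto I_h$ from the category of cohomological functors on $\cT^c$ with finite dimensional values to $\cT$, together with natural isomorphisms $\Hom(Q,I_h)\cong h(Q)$ for $Q\in\cT^c$.
\end{lemma}

\begin{proof}
Extend the homological functor $Q\mapsto h(Q)^\vee$ to a functor $H$ on $\cT$ by \eqref{eq:extension}. By Brown representability, $T\mapsto H(T)^\vee$ is represented by an object $I_h$. Each step is additive and functorial in $h$.
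\end{proof}

\subsection{Idempotent families of morphisms}

The next lemma is a form of a result of Krause \cite{Kr05}. We include a proof. Its last step is the argument used in \cite[Section~1]{Ne10} to construct adjoint functors.

\begin{lemma}
\label{l:idempotent}
Let $\cT$ be a triangulated category with coproducts, and let $\fF$ be a set of morphisms between compact objects. Assume that every $f\in\fF$ can be written as
\[
f=g_2\circ f''\circ g_1\circ f'\circ g_0
\qquad\text{with } f',f''\in\fF.
\]
Put
\[
\cY=\{Y\in\cT\mid \Hom^*(f,Y)=0\text{ for all }f\in\fF\}.
\]
Then $\cS={}^\perp\cY$ is a smashing subcategory. It is nonzero if $\fF$ contains a nonzero morphism.
\end{lemma}

\begin{proof}
The class $\cY$ is closed under shifts, direct summands and coproducts. Let $Y_1\to Y\to Y_2$ be a triangle with $Y_1,Y_2\in\cY$. Let $f\in\fF$, and let $\varphi$ be a morphism from the target of $f$ to $Y$. Then $\varphi g_2f''$ becomes zero in $Y_2$, so it lifts to $Y_1$. The composition of this lift with $g_1f'$ vanishes. Hence $\varphi f=0$. The same applies to the shifts of $Y$, so $\cY$ is a triangulated subcategory.

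We claim that every $T\in\cT$ has a \emph{preenvelope}. This is a morphism $\eta\colon T\to Y$ with $Y\in\cY$ through which all morphisms from $T$ to objects of $\cY$ factor. Put $T_0=T$. Given $T_n$, consider all pairs consisting of a shift $f\colon P\to P'$ of a member of $\fF$ and a morphism $\varphi\colon P'\to T_n$. Let $T_{n+1}$ be the cone of the morphism $\bigoplus P\to T_n$ with components $\varphi f$. Let $Y$ be the homotopy colimit of the $T_n$. A morphism from a compact object to $Y$ factors through some $T_n$, so $Y\in\cY$. A morphism from $T$ to an object of $\cY$ extends successively to all $T_n$, and hence to $Y$. This proves the claim.

Let $C$ be the cone of $\eta$, choose a preenvelope $C\to Y_1$, and complete the composition $Y\to C\to Y_1$ to a triangle
\[
Y_2\xrightarrow{j}Y\to Y_1.
\]
Then $Y_2\in\cY$, and $\eta$ factors through $j$. Since $\eta$ is a preenvelope, there is $r\colon Y\to Y_2$ such that $e=jr$ satisfies $e\eta=\eta$.

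Suppose that $\psi\colon Y\to Y'$ satisfies $Y'\in\cY$ and $\psi\eta=0$. Then $\psi$ factors through $C$, hence through $Y_1$, and so $\psi e=0$. Taking $\psi=\id-e$ shows that $e$ is idempotent. Let $LT\in\cY$ be its image. The properties just proved say that $T\to LT$ induces a bijection $\Hom(LT,Y')\to\Hom(T,Y')$ for each $Y'\in\cY$. We obtain a triangle
\[
RT\to T\to LT
\]
with $RT\in\cS$. Thus $R$ is right adjoint to the inclusion of $\cS$. It preserves coproducts because both $\cS$ and $\cY$ are closed under coproducts.

If $\cS=0$, then $\cY=\cT$, and this forces all members of $\fF$ to vanish.
\end{proof}

\subsection{Curves}

The following analogue of the theorem of Krause and \v{S}\v{t}ov\'{\i}\v{c}ek \cite{KS} shows that our counterexamples have the least possible dimension. It is not needed for their construction.

\begin{proposition}
\label{p:curves}
The telescope conjecture holds for every smooth projective curve $X$.
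\end{proposition}

\begin{proof}
Let $\cS\subset D(X)$ be smashing, and let $R$ be the right adjoint of its inclusion. Since $\Qcoh(X)$ is hereditary, each complex is the direct sum of its shifted cohomology sheaves. Hence $\cS$ contains the cohomology sheaves of its objects. Applying this to cones shows that the kernel, cokernel and image of a morphism between sheaves in $\cS$ belong to $\cS$.

It suffices to prove that every nonzero object of $\cS$ receives a nonzero morphism from a perfect complex in $\cS$. We may assume that the object is a sheaf $Z$. Choose a nonzero coherent subsheaf $P\subset Z$, and apply \eqref{eq:extension} to the functor $\Hom(P,R(-))$. It shows that the inclusion of $P$ factors as
\[
P\to RQ\to Q\to Z
\]
with $Q$ perfect. The image of $\mathcal{H}^0(RQ)\to Z$ belongs to $\cS$ and contains $P$. It is coherent because it is contained in the image of $\mathcal{H}^0(Q)$.
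\end{proof}

\section{Branching families of sheaves}
\label{s:criterion}

In this section $X$ is a smooth projective variety.

\subsection{Counting functors}

A \emph{semibrick} is a set $U$ of coherent sheaves on $X$ such that $\Hom(S,S)=k$ for all $S\in U$ and $\Hom(S,S')=0$ for distinct $S,S'\in U$. Let $\cB(U)\subset\Coh(X)$ be the full subcategory of sheaves having a finite filtration with subquotients in $U$. It is closed under kernels, cokernels and extensions. It is an abelian category of finite length whose simple objects are the members of $U$, see \cite[1.2]{Ri}. Consequently, $\thick(U)$ consists of the complexes with bounded cohomology whose cohomology sheaves lie in $\cB(U)$. We denote Jordan--H\"older multiplicities in $\cB(U)$ by $[M:S]$.

For a class $e\in\Ext^1_X(S,S')$ we write
\[
0\to S'\to M(e)\to S\to 0
\]
for the corresponding extension.

\begin{definition}
A \textbf{counting functor} for $S\in U$ is a contravariant exact functor $h$ from $\cB(U)$ to vector spaces such that $\dim h(M)=[M:S]$ for all $M$.

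Let $S,S'\in U$ be distinct, with counting functors $h,h'$. A morphism $h'\to h$ \textbf{detects} a class $e\in\Ext^1_X(S,S')$ if the map $h'(M(e))\to h(M(e))$ of one-dimensional spaces is bijective.
\end{definition}

The category $\Ind\cB(U)$ is a locally Noetherian Grothendieck category. Its objects correspond to the contravariant left exact functors from $\cB(U)$ to vector spaces, and the injective objects correspond to the exact functors \cite[Chapitre~II]{Ga}.

\begin{lemma}
\label{l:counting}
Every $S\in U$ has a counting functor. If $S,S'\in U$ are distinct, with counting functors $h,h'$, then every nonzero $e\in\Ext^1_X(S,S')$ is detected by some morphism $h'\to h$.
\end{lemma}

\begin{proof}
If $E_S$ is an injective hull of $S$ in $\Ind\cB(U)$, then $\Hom(-,E_S)$ is a counting functor for $S$.

Write $h=\Hom(-,E)$ and $h'=\Hom(-,E')$ with $E$ and $E'$ injective. Choose nonzero morphisms $\pi\colon M(e)\to E$ and $\iota\colon M(e)\to E'$. Since $\Hom(S,E')=0$, the morphism $\iota$ does not vanish on $S'$. As $e\neq 0$, the object $S'$ is the only simple subobject of $M(e)$. So $\iota$ is a monomorphism. Extending $\pi$ along $\iota$ gives a morphism $E'\to E$ that detects $e$.
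\end{proof}

\subsection{The criterion}

Let $W$ be the set of finite words in the letters $0$ and $1$. We write $\varnothing$ for the empty word and $|w|$ for the length of $w$.

\begin{definition}
\label{d:branching}
A \textbf{branching family} on $X$ is a semibrick $U$ consisting of pairwise distinct sheaves
\[
A_w,\quad B_w,\quad C_{w0},\quad C_{w1}\qquad(w\in W),
\]
together with nonzero classes
\[
a_w\in\Ext^1_X(A_w,B_w),\quad
b_{wi}\in\Ext^1_X(B_w,C_{wi}),\quad
c_{wi}\in\Ext^1_X(A_{wi},C_{wi})
\]
for $w\in W$ and $i\in\{0,1\}$, such that the following two conditions hold for each $w$.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} The Yoneda product $b_{w1}a_w\in\Ext^2_X(A_w,C_{w1})$ is zero.
\item\label{B2} There are counting functors $h_A,h_B,h_C$ on $\cB(U)$ for $A_w,B_w,C_{w0}$, respectively, and morphisms
\[
h_C\xrightarrow{\beta}h_B\xrightarrow{\alpha}h_A
\]
such that $\alpha$ detects $a_w$, $\beta$ detects $b_{w0}$, and $\alpha\beta=0$.
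\end{enumerate}
\end{definition}

The extension classes form an infinite tree in which the following pattern is repeated.
\[
\xymatrix@R=1pc@C=3pc{
&& C_{w0} & A_{w0}\ar[l]_-{c_{w0}}\\
A_w\ar[r]^-{a_w} & B_w\ar[ur]^-{b_{w0}}\ar[dr]_-{b_{w1}}\\
&& C_{w1} & A_{w1}\ar[l]^-{c_{w1}}
}
\]
We stress that no $\Ext$ group of positive degree is required to vanish.

\begin{theorem}
\label{t:criterion}
If $X$ carries a branching family, then the telescope conjecture fails strongly for $X$.
\end{theorem}

The proof occupies the remaining subsections. We fix a branching family $U$.

\subsection{Test objects}

Introduce pairwise distinct labels $r_w,s_w,t_w$ for $w\in W$. To each label $v$ we attach a subset $U(v)\subset U$ as follows:
\begin{gather*}
U(r_w)=\{B_w,C_{w1}\},\qquad U(t_w)=\{A_w,B_w,C_{w0}\},\\
U(s_w)=\{A_w,C_w\}\quad\text{for }w\neq\varnothing,
\end{gather*}
and $U(s_\varnothing)$ is empty. We say that $S\in U$ \emph{occurs} in $Q\in\thick(U)$ if it is a composition factor of some cohomology sheaf of $Q$.

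\begin{lemma}
\label{l:test}
There are objects $Z_v\in D(X)$, one for each label $v$, with the following properties.
\begin{enumerate}
\item\label{test-a} Let $Q\in\thick(U)$. If no member of $U(v)$ occurs in $Q$, then $\Hom^*(Q,Z_v)=0$. If exactly one member of $U(v)$ occurs in $Q$, then $\Hom^*(Q,Z_v)\neq0$.
\item\label{test-b} We have $\Hom^*(M(e),Z_v)=0$ if $(e,v)$ is one of the pairs
\[
(a_w,t_w),\quad (b_{w0},t_w),\quad (b_{w1},r_w),\quad (c_{wi},s_{wi}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If $h$ is a counting functor for $S$, then $h\circ\mathcal{H}^0$ is a cohomological functor on $\thick(U)$. Lemma~\ref{l:represent}, applied to $\Loc(U)$, gives an object $I(h)\in\Loc(U)\subset D(X)$ such that
\begin{equation}
\label{eq:I}
\Hom^*(Q,I(h))\cong\bigoplus_n h(\mathcal{H}^n(Q))
\end{equation}
naturally in $h$ and in $Q\in\thick(U)$. This space is nonzero precisely when $S$ occurs in $Q$.

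Put $Z_{s_\varnothing}=0$. Let $(e,v)$ be $(b_{w1},r_w)$ or $(c_{wi},s_{wi})$. By Lemma~\ref{l:counting} there is a morphism $h'\to h$ of counting functors that detects $e$. Let $Z_v$ be the cone of $I(h')\to I(h)$. Then $\Hom^*(M(e),Z_v)=0$ by \eqref{eq:I}.

For $v=t_w$ take the data of \ref{B2}, and form a triangle
\[
J\to I(h_B)\xrightarrow{I(\alpha)}I(h_A).
\]
Since $I(\alpha)I(\beta)=0$, the morphism $I(\beta)$ lifts to a morphism $\gamma\colon I(h_C)\to J$. Let $Z_{t_w}$ be the cone of $\gamma$.

The functor $\Hom^*(M(a_w),-)$ vanishes on $I(h_C)$. It also vanishes on $J$, because $\alpha$ detects $a_w$. Hence it vanishes on $Z_{t_w}$. The functor $\Hom^*(M(b_{w0}),-)$ vanishes on $I(h_A)$, so it inverts $J\to I(h_B)$. It inverts $I(\beta)$, because $\beta$ detects $b_{w0}$. Hence it inverts $\gamma$ and vanishes on $Z_{t_w}$. This proves \ref{test-b}.

Each $Z_v$ is an iterated extension of shifts of objects $I(h)$, with one such object for each member of $U(v)$. So \ref{test-a} follows from \eqref{eq:I}.
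\end{proof}

For $Q\in\thick(U)$ put
\[
\sigma(Q)=\{v\mid\Hom^*(Q,Z_v)\neq0\}.
\]
This set is invariant under shifts. For any term of a triangle it is contained in the union of the sets of the other two terms. Lemma~\ref{l:test}\ref{test-a} gives
\begin{equation}
\label{eq:simple}
\begin{aligned}
\sigma(A_w)&\subset\{s_w,t_w\},&\qquad \sigma(B_w)&\subset\{r_w,t_w\},\\
\sigma(C_{w0})&\subset\{s_{w0},t_w\},& \sigma(C_{w1})&\subset\{s_{w1},r_w\}.
\end{aligned}
\end{equation}
Together with Lemma~\ref{l:test}\ref{test-b}, this gives
\begin{equation}
\label{eq:double}
\begin{aligned}
\sigma(M(a_w))&\subset\{s_w,r_w\},\\
\sigma(M(b_{w0}))&\subset\{r_w,s_{w0}\},&\qquad \sigma(M(b_{w1}))&\subset\{t_w,s_{w1}\},\\
\sigma(M(c_{w0}))&\subset\{t_{w0},t_w\},& \sigma(M(c_{w1}))&\subset\{t_{w1},r_w\}.
\end{aligned}
\end{equation}

By \ref{B1}, the class $b_{w1}$ is the restriction of a class in $\Ext^1_X(M(a_w),C_{w1})$. The middle term $K_w$ of such a class lies in two exact sequences
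\begin{gather*}
0\to C_{w1}\to K_w\to M(a_w)\to0,\\
0\to M(b_{w1})\to K_w\to A_w\to0.
\end{gather*}
The first shows that $\sigma(K_w)\subset\{s_w,s_{w1},r_w\}$, and the second that $\sigma(K_w)\subset\{s_w,s_{w1},t_w\}$. Therefore
\begin{equation}
\label{eq:triple}
\sigma(K_w)\subset\{s_w,s_{w1}\}.
\end{equation}

\subsection{Factorizations}

Let $x,y$ be distinct labels and let $Q\in\thick(U)$. A morphism $f\colon P\to P'$ in $\thick(U)$ has \emph{type} $(x,Q,y)$ if $\sigma(P)\subset\{x\}$, $\sigma(P')\subset\{y\}$, and the cone of $f$ is isomorphic to a shift of $Q$. In this case
\begin{equation}
\label{eq:killed}
\Hom^*(f,Z_v)=0\qquad\text{for all }v,
\end{equation}
because the source or the target of this linear map is zero.

\begin{lemma}
\label{l:subdivide}
Let $x,y,z$ be pairwise distinct labels, and let $Q_1\to Q\to Q_2$ be a triangle in $\thick(U)$ with $\sigma(Q_1)\subset\{x,z\}$ and $\sigma(Q_2)\subset\{z,y\}$. Then every morphism of type $(x,Q,y)$ is a composition $f_2f_1$, where $f_1$ has type $(x,Q_1,z)$ and $f_2$ has type $(z,Q_2,y)$.
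\end{lemma}

\begin{proof}
After shifting we may assume that the given morphism $f$ lies in a triangle $P\xrightarrow{f}P'\to Q$. The octahedral axiom for $P'\to Q\to Q_2$ gives triangles
\[
P\xrightarrow{f_1}P''\to Q_1,\qquad P''\xrightarrow{f_2}P'\to Q_2
\]
with $f=f_2f_1$. They show that $\sigma(P'')\subset\{x,z\}\cap\{z,y\}=\{z\}$.
\end{proof}

\begin{lemma}
\label{l:branch}
Let $w\in W$.
\begin{enumerate}
\item\label{branch-a} Every morphism of type $(s_w,A_w,t_w)$ is a composition $f_2f_1$, where $f_1$ has type $(s_w,M(a_w),r_w)$ and $f_2$ has type $(r_w,B_w,t_w)$.
\item\label{branch-b} Every morphism of type $(r_w,B_w,t_w)$ has the form $g'fg$ with $f$ of type $(s_{w0},A_{w0},t_{w0})$.
\item\label{branch-c} Every morphism of type $(s_w,M(a_w),r_w)$ has the form $g'fg$ with $f$ of type $(s_{w1},A_{w1},t_{w1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:simple}, \eqref{eq:double} and \eqref{eq:triple}, each row of the following table satisfies the assumptions of Lemma~\ref{l:subdivide}. The triangles come from the defining extensions.
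\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|ccc}
 & Q_1\to Q\to Q_2 & x & z & y\\ \hline
1 & M(a_w)\to A_w\to B_w[1] & s_w & r_w & t_w\\
2 & M(b_{w0})\to B_w\to C_{w0}[1] & r_w & s_{w0} & t_w\\
3 & A_{w0}[-1]\to C_{w0}\to M(c_{w0}) & s_{w0} & t_{w0} & t_w\\
4 & K_w\to M(a_w)\to C_{w1}[1] & s_w & s_{w1} & r_w\\
5 & A_{w1}[-1]\to C_{w1}\to M(c_{w1}) & s_{w1} & t_{w1} & r_w
\end{array}
\]
Row~1 proves \ref{branch-a}. For \ref{branch-b}, factor the given morphism using row~2. The second factor has type $(s_{w0},C_{w0},t_w)$, so row~3 applies to it. The first factor so obtained has the required type. Rows~4 and~5 prove \ref{branch-c} in the same way.
\end{proof}

\subsection{Proof of the criterion}

\begin{proof}[Proof of Theorem~\ref{t:criterion}]
Consider all morphisms in $\thick(U)$ that have type $(s_w,A_w,t_w)$ for some $w\in W$. Let $\fF$ be a set of representatives of their isomorphism classes. By Lemma~\ref{l:branch}, it satisfies the factorization assumption of Lemma~\ref{l:idempotent}. Let $\cY$ and $\cS={}^\perp\cY$ be the resulting subcategories of $D(X)$. Then $\cS$ is smashing.

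Since $Z_{s_\varnothing}=0$, we have $\sigma(M(a_\varnothing))\subset\{r_\varnothing\}$ and $\sigma(A_\varnothing)\subset\{t_\varnothing\}$. So the surjection $M(a_\varnothing)\to A_\varnothing$ is a nonzero morphism of type $(r_\varnothing,B_\varnothing,t_\varnothing)$. By Lemma~\ref{l:branch}\ref{branch-b} it has a member of $\fF$ as a factor. This member is nonzero, and hence $\cS\neq0$.

Assume that $\cS$ contains a nonzero perfect complex $Q$. We have $U^\perp\subset\cY$, so $\cS\subset{}^\perp(U^\perp)=\Loc(U)$, and therefore $Q\in\thick(U)$. By \eqref{eq:killed}, all $Z_v$ belong to $\cY$. Thus $\Hom^*(Q,Z_v)=0$ for all $v$.

Give the sheaves $C_w$, $A_w$, $B_w$ the depths $3|w|-1$, $3|w|$, $3|w|+1$, respectively. The members of $U$ that occur in $Q$ form a finite nonempty set. Let $S$ be one of greatest depth, and put
\[
v=\begin{cases}
s_w&\text{if }S=C_w,\\
t_w&\text{if }S=A_w,\\
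r_w&\text{if }S=B_w.
\end{cases}
\]
In each case $S\in U(v)$, and all other members of $U(v)$ have greater depth than $S$. So exactly one member of $U(v)$ occurs in $Q$. Lemma~\ref{l:test}\ref{test-a} gives $\Hom^*(Q,Z_v)\neq0$, a contradiction.
\end{proof}

\section{Curves on divisors}

\subsection{Construction of a branching family}

Let $\Gamma$ be a smooth projective curve of genus $g\geq2$. The infinite set $\Pic^0(\Gamma)$ of line bundles of degree zero is a semibrick. For any two of its members $L,L'$ we have
\begin{equation}
\label{eq:curve}
\Ext^1_\Gamma(L,L')\neq0,\qquad\Ext^2_\Gamma(L,L')=0,
\end{equation}
the first statement because $\chi(L,L')=1-g<0$.

\begin{theorem}
\label{t:divisor}
Let $X$ be a smooth projective variety and $\Delta\subset X$ an effective divisor. Let $\Gamma\subset\Delta$ be a smooth projective curve of genus at least two, with ideal sheaf $\cI\subset\cO_X$. Put $N=\cO_X(\Delta)|_\Gamma$. Assume that
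\begin{enumerate}
\item\label{div-a} $N$ has degree zero and is not trivial;
\item\label{div-b} the morphism $N^{-1}\to\cI/\cI^2$ induced by $\cO_X(-\Delta)\subset\cI$ has a left inverse.
\end{enumerate}
Then the telescope conjecture fails strongly for $X$.
\end{theorem}

\begin{proof}
We construct a branching family and apply Theorem~\ref{t:criterion}.

\emph{The sheaves.} Choose line bundles $A_w,B_w,C_{w1}\in\Pic^0(\Gamma)$ for all $w\in W$, one after the other, so that the quotient of any two different entries of this list is none of $\cO_\Gamma$, $N$, $N^{-1}$. At each step only finitely many choices are excluded. Put
\[
C_{w0}=B_w\otimes N^{-1}.
\]
By \ref{div-a}, all these line bundles have degree zero and are pairwise non-isomorphic. So they form a semibrick $U$ on $X$. Our choices also ensure that
\begin{equation}
\label{eq:missing}
A_w\otimes N^{-1}\notin U\qquad\text{for all }w\in W.
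\end{equation}

\emph{The extension classes.} Let $a_w$, $b_{w1}$ and $c_{wi}$ be the classes of nonsplit extensions on $\Gamma$. These exist by \eqref{eq:curve}, and they remain nonsplit on $X$. The product $b_{w1}a_w$ comes from $\Ext^2_\Gamma(A_w,C_{w1})=0$, so \ref{B1} holds.

For a coherent sheaf $M$ on $X$ let
\[
\theta_M\colon M(-\Delta)\to M
\]
be multiplication by the equation of $\Delta$. A left inverse as in \ref{div-b} gives a surjection $\cI\to N^{-1}$. Its kernel defines a closed subscheme $\Gamma'\subset X$, which is a square zero extension of $\Gamma$ by $N^{-1}$. By construction, $\cO_X(-\Delta)$ maps onto the ideal $N^{-1}\subset\cO_{\Gamma'}$. Since $H^2(\Gamma,N^{-1})=0$, the line bundle $B_w$ extends to a line bundle on $\Gamma'$. This line bundle is an extension of $B_w$ by $C_{w0}$; let $b_{w0}$ be its class. Then
\begin{equation}
\label{eq:image}
\text{the image of }\theta_{M(b_{w0})}\text{ is }C_{w0}.
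\end{equation}
In particular $b_{w0}\neq0$, because $\theta$ vanishes on sheaves of $\cO_\Gamma$-modules.

\emph{Condition \ref{B2}.} Fix $w$, and abbreviate $C=C_{w0}$ and $A'=A_w\otimes N^{-1}$. View $V=\Pic^0(\Gamma)$ as a semibrick on $X$. The category $\cB(V)\subset\Coh(X)$ contains $\cB(U)$, and $M\mapsto M(-\Delta)$ is an exact autoequivalence of $\cB(V)$. It maps $a_w$ to a nonzero class in $\Ext^1_X(A',C)$. By Lemma~\ref{l:counting} there are counting functors $g_C$ and $g_{A'}$ on $\cB(V)$ and a morphism $\varphi\colon g_C\to g_{A'}$ that detects this class.

For $M\in\cB(U)$ put
\[
h_C(M)=g_C(M),\quad h_B(M)=g_C(M(-\Delta)),\quad h_A(M)=g_{A'}(M(-\Delta)).
\]
These are counting functors for $C_{w0}$, $B_w$ and $A_w$. Define
\[
\beta_M=g_C(\theta_M),\qquad\alpha_M=\varphi_{M(-\Delta)}.
\]
Then $\alpha$ detects $a_w$ by the choice of $\varphi$. Since $g_C$ is exact, \eqref{eq:image} shows that $\beta_{M(b_{w0})}$ has rank one. So $\beta$ detects $b_{w0}$. Finally, naturality of $\varphi$ gives a commutative square
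\[
\xymatrix@C=4pc{
g_C(M)\ar[r]^-{\beta_M}\ar[d]_-{\varphi_M} & g_C(M(-\Delta))\ar[d]^-{\alpha_M}\\
g_{A'}(M)\ar[r]^-{g_{A'}(\theta_M)} & g_{A'}(M(-\Delta)).
}
\]
For $M\in\cB(U)$ its lower left corner vanishes, by \eqref{eq:missing}. Hence $\alpha\beta=0$.
\end{proof}

\subsection{Consequences}

\begin{corollary}
\label{c:surfaces}
Let $X$ be a smooth projective surface containing a smooth curve $\Gamma$ of genus at least two whose normal bundle is nontrivial of degree zero. Then the telescope conjecture fails strongly for $X$. In particular, it fails strongly for a suitable blow-up of $\PP^1\times\PP^1$ in twelve points.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{t:divisor} with $\Delta=\Gamma$. The morphism in assumption \ref{div-b} is then an isomorphism.

A smooth curve $\Gamma\subset\PP^1\times\PP^1$ of bidegree $(2,3)$ has genus two and self-intersection twelve. Choose distinct points $p_1,\dots,p_{12}\in\Gamma$ such that $\cO(\Gamma)|_\Gamma(-\sum p_j)$ is nontrivial. Once the first eleven points are chosen, nontriviality excludes at most one value of $p_{12}$. This line bundle is the normal bundle of the strict transform of $\Gamma$ in the blow-up of these points.
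\end{proof}

\begin{corollary}[{Failure in every birational class}]
\label{c:birational}
Let $X$ be a smooth projective variety of dimension at least two. Then the telescope conjecture fails strongly for the blow-up of $X$ in a suitable finite set of points.
\end{corollary}

\begin{proof}
By Bertini's theorem there are a smooth closed surface $\Sigma\subset X$ and a very ample divisor $\Delta\subset X$ such that the scheme $\Gamma=\Delta\cap\Sigma$ is a smooth curve. Taking $\Delta$ sufficiently ample, we can assume that $\Gamma$ has genus at least two. Put $d=\Delta\cdot\Gamma>0$. As in the previous proof, choose distinct points $p_1,\dots,p_d\in\Gamma$ such that
\[
N=\cO_X(\Delta)|_\Gamma(-p_1-\dots-p_d)
\]
is nontrivial.

Let $\pi\colon\widetilde X\to X$ be the blow-up of these points, with exceptional divisors $E_j$. Let $\widetilde\Sigma$ and $\widetilde\Gamma\cong\Gamma$ be the strict transforms of $\Sigma$ and $\Gamma$. The divisor $\widetilde\Delta=\pi^*\Delta-\sum E_j$ is effective, and its scheme-theoretic intersection with the smooth surface $\widetilde\Sigma$ is $\widetilde\Gamma$. We have $\cO(\widetilde\Delta)|_{\widetilde\Gamma}\cong N$, so assumption \ref{div-a} of Theorem~\ref{t:divisor} holds for $(\widetilde X,\widetilde\Delta,\widetilde\Gamma)$. The restriction map from the conormal bundle of $\widetilde\Gamma$ in $\widetilde X$ to its conormal bundle $N^{-1}$ in $\widetilde\Sigma$ is a left inverse as required in \ref{div-b}.
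\end{proof}

\begin{corollary}
\label{c:fano}
The telescope conjecture fails strongly for the blow-up $X$ of $\PP^3$ along a line.
\end{corollary}

\begin{proof}
Let $\Delta\cong\PP^1\times\PP^1$ be the exceptional divisor. Its normal bundle is $\cO(1,-1)$. A smooth curve $\Gamma\subset\Delta$ of bidegree $(3,3)$ has genus four, and $N=\cO(1,-1)|_\Gamma$ has degree zero. The groups $H^0(\Delta,\cO(1,-1))$ and $H^1(\Delta,\cO(-2,-4))$ vanish. Hence $H^0(\Gamma,N)=0$, and $N$ is nontrivial.

Consider the exact sequence of normal bundles
\[
0\to N_{\Gamma/\Delta}\to N_{\Gamma/X}\to N\to0.
\]
The line bundle $N_{\Gamma/\Delta}\otimes N^{-1}$ has degree $18$, while the canonical bundle of $\Gamma$ has degree $6$. So its first cohomology vanishes and the sequence splits. Dualizing gives assumption \ref{div-b} of Theorem~\ref{t:divisor}.
\end{proof}

\section{Products of curves}

Condition \ref{B2} can also be obtained from the fact that operations on the two factors of a product commute. This yields counterexamples with ample canonical bundle.

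Let $\Gamma_1,\Gamma_2$ be smooth projective curves. For vector bundles $P_i$ and quasi-coherent sheaves $E_i$ on $\Gamma_i$, the K\"unneth formula gives a natural isomorphism of graded vector spaces
\begin{equation}
\label{eq:kuenneth}
\Ext^*_{\Gamma_1}(P_1,E_1)\otimes\Ext^*_{\Gamma_2}(P_2,E_2)
\cong\Ext^*_{\Gamma_1\times\Gamma_2}(P_1\boxtimes P_2,E_1\boxtimes E_2),
\end{equation}
see \cite[Section~4.1]{LS}.

\begin{theorem}
\label{t:products}
If $\Gamma_1$ and $\Gamma_2$ have genus at least two, then the telescope conjecture fails strongly for $X=\Gamma_1\times\Gamma_2$.
\end{theorem}

\begin{proof}
Choose pairwise distinct $F_w,G_w,H_w\in\Pic^0(\Gamma_1)$ for $w\in W$, and pairwise distinct $L_0,L_1,\ldots\in\Pic^0(\Gamma_2)$. Let $n(w)$ be the number of letters $0$ in $w$. Put
\begin{align*}
A_w&=F_w\boxtimes L_{n(w)},& B_w&=G_w\boxtimes L_{n(w)},\\
C_{w0}&=G_w\boxtimes L_{n(w)+1},& C_{w1}&=H_w\boxtimes L_{n(w)}.
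\end{align*}
By \eqref{eq:kuenneth} these sheaves form a semibrick $U$.

The two sheaves to be joined by any one of $a_w$, $b_{w1}$, $c_{wi}$ have the same second factor. Define each of these classes as the external product of a nonsplit extension on $\Gamma_1$ with this common factor. Define $b_{w0}$ as the external product of $G_w$ with a nonsplit extension of $L_{n(w)}$ by $L_{n(w)+1}$ on $\Gamma_2$. By \eqref{eq:curve} and \eqref{eq:kuenneth} these classes exist, are nonzero, and satisfy \ref{B1}.

For $L\in\Pic^0(\Gamma_i)$ let $E(L)$ be an injective hull of $L$ in $\Ind\cB(\Pic^0(\Gamma_i))$, where $\cB$ is now formed on $\Gamma_i$. Taking the colimit, we view $E(L)$ as a quasi-coherent sheaf. For $L'\in\Pic^0(\Gamma_i)$, the functors $\Ext^m_{\Gamma_i}(L',-)$ commute with filtered colimits. As $\cB(\Pic^0(\Gamma_i))$ is closed under extensions, injectivity of $E(L)$ implies $\Ext^1_{\Gamma_i}(L',E(L))=0$. Thus $\Ext^*_{\Gamma_i}(L',E(L))$ is $k$, placed in degree zero, if $L'=L$, and it is zero otherwise.

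Let $F\in\Pic^0(\Gamma_1)$ and $L\in\Pic^0(\Gamma_2)$. By \eqref{eq:kuenneth} and induction on the length, the functor
\[
\Hom_X(-,E(F)\boxtimes E(L))
\]
is exact on $\cB(U)$. It is a counting functor for $F\boxtimes L$ if this sheaf belongs to $U$, and it is zero otherwise.

Fix $w$ and write $n=n(w)$. Lemma~\ref{l:counting} provides morphisms
\[
\varphi\colon E(G_w)\to E(F_w),\qquad\psi\colon E(L_{n+1})\to E(L_n)
\]
that detect the extensions used to define $a_w$ and $b_{w0}$. Consider the commutative square
\[
\xymatrix@C=4pc{
E(G_w)\boxtimes E(L_{n+1})\ar[r]^-{\id\boxtimes\psi}\ar[d]_-{\varphi\boxtimes\id}
& E(G_w)\boxtimes E(L_n)\ar[d]^-{\varphi\boxtimes\id}\\
E(F_w)\boxtimes E(L_{n+1})\ar[r]^-{\id\boxtimes\psi}
& E(F_w)\boxtimes E(L_n).
}
\]
Its top and right arrows induce morphisms $\beta\colon h_C\to h_B$ and $\alpha\colon h_B\to h_A$ between counting functors for $C_{w0}$, $B_w$ and $A_w$. By \eqref{eq:kuenneth} they detect $b_{w0}$ and $a_w$. The lower left corner represents the zero functor on $\cB(U)$, since $F_w\boxtimes L_{n+1}\notin U$. Hence $\alpha\beta=0$. This proves \ref{B2}, and Theorem~\ref{t:criterion} applies.
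\end{proof}

\end{document}
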